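\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\one}{\mathbf{1}}

\title[A nonsingular ergodic theorem along trapezoids]{A nonsingular ergodic theorem along trapezoids \\ and the Lie groups that admit one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the nonsingular pointwise ergodic theorem, and with it Hopf's ratio ergodic theorem, for every connected Lie group in which no element has adjoint eigenvalues both inside and outside the unit circle. The averages are taken along one F{\o}lner sequence, independent of the action, and they satisfy the weak $(1,1)$ maximal inequality. Besides all connected Lie groups of polynomial growth, this class contains groups of exponential growth, such as the $ax+b$ group and all other solvable groups of negative curvature.

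Conversely, no other connected Lie group has an exhausting F{\o}lner sequence of regular compact sets with this maximal inequality. Our averaging sets are continuous analogues of the backward trees of Tserunyan and Zomback, and the proof adapts their tiling argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hopf's ratio ergodic theorem \cite{Hopf} concerns a conservative ergodic flow $(T_t)$ preserving a $\sigma$-finite measure $m$. It says that for integrable $f$ and $h$ with $\int h\,dm\neq0$, the quotient $\int_{-n}^n f(T_tx)\,dt\big/\int_{-n}^n h(T_tx)\,dt$ converges a.e.\ to $\int f\,dm/\int h\,dm$. Following Hurewicz \cite{Hur}, one can dispense with the invariant measure by weighting the averages with the Radon--Nikodym cocycle.

These averages make sense for other groups. Let $G$ be a locally compact group with left Haar measure $dg$, acting on a standard probability space $(X,\mu)$. Suppose that the action is \textbf{nonsingular} (i.e.\ $g_*\mu\sim\mu$ for all $g$), with Radon--Nikodym cocycle $\rho_x(g)$. For compact $F\subseteq G$ of positive measure, put
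\[
A_Ff(x):=\frac{\int_F f(gx)\rho_x(g)\,dg}{\int_F\rho_x(g)\,dg}.
\]
By a theorem of Lindenstrauss \cite{Lin01}, every amenable group has a sequence $(F_n)$ such that $A_{F_n}f$ converges for all probability-measure-preserving (pmp) actions. Hochman \cite{Hoc13} showed that this is false for nonsingular actions. This raises the question, stated explicitly by Jarrett \cite{Jar} in the countable setting, of which groups have a single sequence that works for all nonsingular actions. Among noncompact connected Lie groups, the only cases we know of in the literature are $\R^d$ and the Heisenberg groups (see Section~\ref{subsec:history}).

\subsection{Results}

We answer this question for connected Lie groups, with the ergodic theorem understood to include its maximal inequality. The answer depends not on the growth of the group, but on whether an element can expand and contract at the same time.

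Call an element $g$ of a Lie group a \textbf{saddle} if $\Ad(g)$ has an eigenvalue of modulus $>1$ and an eigenvalue of modulus $<1$. A compact set is \textbf{regular} if it is the closure of its interior. A sequence $(F_n)$ is \textbf{exhausting} if each compact set is contained in all but finitely many $F_n$, and \textbf{F{\o}lner} if $|sF_n\triangle F_n|/|F_n|\to0$ for each $s\in G$.

\begin{theorem}[Nonsingular ergodic along trapezoids]\label{thm:main}
Let $G$ be a connected Lie group without saddles. There are a constant $C$ and an increasing exhausting F{\o}lner sequence $(F_n)$ of regular compact subsets of $G$ such that the following hold for every nonsingular action $G\curvearrowright(X,\mu)$ and every $f\in L^1(X,\mu)$.
\begin{enumerate}[(a)]
\item\label{item:ptwise} $A_{F_n}f\to\overline f$ a.e., where $\overline f$ is the conditional expectation of $f$ on the $\sigma$-algebra of invariant sets.
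\item\label{item:max} $\mu\{\sup_nA_{F_n}|f|>\alpha\}\le C\|f\|_1/\alpha$ for all $\alpha>0$.
\end{enumerate}
\end{theorem}

The action need not be free, ergodic or conservative. The theorem applies to all connected Lie groups of polynomial growth, in particular to nilpotent groups of any step. It also applies to the $ax+b$ group, and to every simply connected solvable group with a left-invariant metric of negative curvature. To our knowledge, these are the first groups of exponential growth shown to satisfy Hopf's theorem, in the following form.

\begin{cor}[Ratio ergodic along trapezoids]\label{cor:ratio}
Let $G$ and $(F_n)$ be as in Theorem~\ref{thm:main}, and let $G\curvearrowright(X,m)$ be an ergodic measure-preserving action on a standard $\sigma$-finite space. For $f,h\in L^1(X,m)$ with $\int h\,dm\ne0$,
\[
\lim_{n\to\infty}\frac{\int_{F_n}f(gx)\,dg}{\int_{F_n}h(gx)\,dg}=\frac{\int f\,dm}{\int h\,dm}\quad\text{for a.e.\ }x.
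\]
\end{cor}

In the other direction, a single saddle rules out the maximal inequality, even without the supremum.

\begin{theorem}[Saddles obstruct the maximal inequality]\label{thm:converse}
Let $G$ be a connected amenable Lie group with a saddle, and let $(F_n)$ be an exhausting sequence of regular compact subsets of $G$. For each $C>0$ and all large $n$, there are a probability measure $\mu$ on $G$ equivalent to Haar measure, $f\in L^1(G,\mu)$, and $\alpha>0$ such that, for the action of $G$ on itself by left translation,
\[
\mu\{A_{F_n}|f|>\alpha\}>C\|f\|_1/\alpha.
\]
\end{theorem}

Since a group with a F{\o}lner sequence is amenable, the two theorems combine as follows.

\begin{cor}[Classification]\label{cor:class}
A connected Lie group satisfies the conclusion of Theorem~\ref{thm:main} if and only if it has no saddle.
\end{cor}

For example, the conclusion fails for $\mathrm{Sol}$ and for the product of two copies of the $ax+b$ group. For Iwasawa groups, the criterion becomes a condition on the rank.

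\begin{cor}[Rank dichotomy]\label{cor:rank}
Let $KAN$ be an Iwasawa decomposition of a noncompact connected semisimple Lie group with finite center. The conclusion of Theorem~\ref{thm:main} always holds for $N$, and it holds for $AN$ if and only if $\dim A=1$.
\end{cor}

The ``only if'' parts of these corollaries use \ref{item:max}. We do not know whether \ref{item:ptwise} alone can hold in a group with a saddle; see Question~\ref{q}.

\subsection{Context and history}\label{subsec:history}

\subsubsection{For abelian and Heisenberg groups}
Becker \cite{Bec} used the Besicovitch covering lemma to prove a ratio maximal inequality for $\R^d$. The same lemma underlies the maximal inequality of Lindenstrauss and Rudolph \cite[Appendix]{Lin06}. Feldman \cite{Fel} proved convergence for $\Z^d$ when the generators act conservatively, and Hochman \cite{Hoc10} proved it for all free nonsingular actions of $\Z^d$ and $\R^d$, along norm balls. Jarrett \cite{Jar} extended Hochman's method to the discrete Heisenberg groups, and Chen \cite{Chen} to the real Heisenberg group. The lack of a ratio theorem for nonabelian horospherical groups is pointed out in \cite{LLLO}.

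\subsubsection{Obstructions}
Hochman \cite{Hoc10} showed that for symmetric increasing sequences in a countable group, the ratio maximal inequality is equivalent to the Besicovitch property. In \cite{Hoc13} he showed that the ratio theorem fails along every sequence in $\bigoplus_{\mathbb N}\Z$, and along word balls in the Heisenberg group, and he obtained convergence in density for groups of polynomial growth. Le Donne and Rigot \cite{LR} proved that a Carnot group has a homogeneous distance with the Besicovitch property only if its step is at most $2$. Our sets escape these obstructions because they are not required to be symmetric, nor to be dilates of one another.

\subsubsection{For trees}
Bowen and Nevo \cite{BN} proved a ratio theorem for free groups along horospheres, which depend on a boundary point. Tserunyan and Zomback \cite{TZ} proved a pointwise ergodic theorem for a countable-to-one pmp transformation, with averages over arbitrary trees of preimages, and Wang \cite{Wang} removed the countability assumption. On the $ax+b$ group, sets shaped like ours were used in harmonic analysis, with a fixed Haar measure, by Giulini and Sj\"ogren \cite{GS} and by Hebisch and Steger \cite{HS}.

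\subsection{A word on the proof}

The proof in \cite{TZ} has two parts. A \emph{local-global bridge} equates the integral of a function with the integral of its cocycle-weighted sums over large pieces of orbits. A \emph{tiling property} then fills these pieces greedily, from the top down, with prescribed trees. The tiling works because when two backward trees meet, one of them contains the root of the other. This fact does not involve the weights, which makes it suitable for arbitrary nonsingular actions.

The $ax+b$ group is a continuous version of a tree with a distinguished end. Identify $g$ with the point $g^{-1}\cdot i$ of the upper half-plane, and consider the rectangles
\[
[x_0-R_2y_0,\ x_0+R_2y_0]\times[y_0e^{-R_1},\ y_0e^{R_1}],\qquad R_2\gg e^{R_1},
\]
with root $(x_0,y_0)$. They are the right translates of one set, the analogue of a complete backward tree with its upper levels removed. Of two such rectangles, the higher is also the wider. So if a point lies in the same quadrant of both, then the higher one contains the root of the lower one, and top-down tiling works. A general group has several widths, one for each layer of a normal series. They all change in the same direction exactly when there is no saddle.

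Two difficulties remain. First, the normal series need not split, so translation shears the faces of a box. We absorb the shear by tapering the faces; a curved face plays a similar role for step $2$ groups in \cite{LR}. Second, the boundaries of the sets must carry negligible weight. Hochman \cite{Hoc10} proves this by induction on a coarse dimension, pigeonholing on the distance to the boundary. We keep the pigeonholing, but replace the induction by a second moment estimate, obtained by using the bridge twice. The passages from a covering lemma to the maximal inequality, and from light boundaries to convergence, are classical \cite{Cal,Bec,Fel,Hoc10}.

\subsubsection*{Organization}
Section~\ref{sec:prelim} introduces coordinates on groups without saddles, and Section~\ref{sec:bridge} contains the bridge lemmas. In Section~\ref{sec:tiling} we construct the trapezoids and prove the tiling property. Theorem~\ref{thm:main} is proved in Section~\ref{sec:ergodic} and Theorem~\ref{thm:converse} in Section~\ref{sec:saddle}. Section~\ref{sec:apps} derives the corollaries and examples.

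\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a connected Lie group, $|F|$ is the left Haar measure of $F\subseteq G$, and all actions are Borel.

\subsection{The Radon--Nikodym cocycle}

Given a nonsingular action on $(X,\mu)$, fix a Borel function $(g,x)\mapsto\rho_x(g)\in(0,\infty)$ such that
\begin{equation}\label{eq:RN}
\int f\,d\mu=\int f(gx)\rho_x(g)\,d\mu(x)
\end{equation}
for all $g\in G$ and Borel $f\ge0$. For each $g,h\in G$, the \textbf{cocycle identity} $\rho_x(gh)=\rho_{hx}(g)\rho_x(h)$ holds for a.e.\ $x$. Hence it holds for a.e.\ triple $(g,h,x)$.

Let $w_x$ be the measure $\rho_x(g)\,dg$ on $G$. By Fubini, $w_x$ is finite on compact sets for a.e.\ $x$. After changing $\rho$ on a null set, this holds for all $x$.

Fix $f\in L^1(X,\mu)$ and a compact $F$ of positive measure. Right translation multiplies $dg$ by a constant, so the cocycle identity gives, for a.e.\ $x\in X$ and a.e.\ $y\in G$,
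\begin{equation}\label{eq:basepoint}
A_Ff(yx)=\frac1{w_x(Fy)}\int_{Fy}f(gx)\,dw_x(g).
\end{equation}

\subsection{Groups without saddles}

Let $\chi(g):=\log|\det\Ad(g)|$. This is a continuous homomorphism $G\to\R$.

\begin{lemma}\label{lem:series}
If $G$ has no saddle, then there are closed connected normal subgroups $G=G_0\supseteq G_1\supseteq\dots\supseteq G_d=\{1\}$ such that each \textbf{layer} $V_k:=G_{k-1}/G_k$ is either
\begin{itemize}
\item compact, in which case we put $\lambda_k:=0$, or
\item a Euclidean space on which each $g\in G$ acts, by conjugation, as a similarity of ratio $e^{\lambda_k(g)}$.
\end{itemize}
In particular, $G$ is amenable. Moreover, $\lambda_k(g)\le\max\{\chi(g),0\}$ for all $k$ and $g$.
\end{lemma}

\begin{proof}
A noncompact semisimple Lie algebra contains a copy of $\mathfrak{sl}_2(\R)$, which would give a saddle. So the Levi subalgebras of $G$ are compact. Quotients of $G$ have no saddles either, so by induction on the dimension it is enough to find a nontrivial $G_{d-1}$.

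If $G$ is semisimple, then it is compact and we take $G$ itself. Otherwise, $G$ has a nontrivial closed connected abelian normal subgroup. If the maximal torus of this subgroup is nontrivial, take that torus. If not, the subgroup is a vector space, and we take a minimal nonzero $G$-invariant subspace $V$. The image of the Lie algebra of $G$ in $\mathfrak{gl}(V)$ acts irreducibly, so it is reductive. Its semisimple part is compact, and by Schur's lemma its center lies in a copy of $\R$ or $\mathbb C$ that commutes with the action. Thus $G$ acts on $V$ through the product of the positive scalars and a compact group, that is, by similarities of some Euclidean norm.

On the Lie algebra of any layer $V_k$, all eigenvalues of $g$ have modulus $e^{\lambda_k(g)}$. Hence $\chi=\sum_k(\dim V_k)\lambda_k$. If $\lambda_k(g)>0$, then all $\lambda_l(g)\ge0$ because $g$ is not a saddle, so $\lambda_k(g)\le\chi(g)$.
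\end{proof}

\subsection{Coordinates}

From here until the end of Section~\ref{sec:ergodic}, $G$ has no saddle and the series of Lemma~\ref{lem:series} is fixed. We view functions on $G/G_k$ as functions on $G$.

Suppose $V_k$ is Euclidean. The bundle $G/G_k\to G/G_{k-1}$ has contractible fiber, so it has a continuous section $\sigma$ with $\sigma(1)=1$. Write the image of $g$ in $G/G_k$ as $v_k(g)\sigma(\bar g)$, where $v_k(g)\in V_k$ and $\bar g$ is the image of $g$ in $G/G_{k-1}$. If $V_k$ is compact, put $v_k:=0$. In both cases $\lambda_k$ factors through $G/G_{k-1}$. Define
\[
r_k(g):=e^{-\lambda_k(g)}|v_k(g)|,\qquad\delta_k(u,h):=e^{-\lambda_k(h)}|v_k(h)-v_k(u)|.
\]
In the Euclidean case, $v_k(u^{-1}h)$ is the sum of $u^{-1}\cdot(v_k(h)-v_k(u))$ and the element $\sigma(\bar u)^{-1}\sigma(\bar h)\sigma(\bar u^{-1}\bar h)^{-1}$ of $V_k$. Therefore
\begin{equation}\label{eq:shear}
r_k(u^{-1}h)\le\delta_k(u,h)+c_k(u,h)
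\end{equation}
for a continuous function $c_k\ge0$ on $(G/G_{k-1})^2$. In the compact case, take $c_k:=0$.

Partition each Euclidean $V_k$ into finitely many Borel \textbf{cones}, so that the directions of any two nonzero vectors in a cone are at distance at most $\frac12$. For compact $V_k$ there is just one cone, $\{0\}$. With $q:=e^{\lambda_k(u)-\lambda_k(h)}$, we always have
\begin{equation}\label{eq:triangle}
\delta_k(u,h)\le r_k(h)+q\,r_k(u),
\end{equation}
and if $v_k(u)$ and $v_k(h)$ lie in the same cone, then
\begin{equation}\label{eq:cone}
\delta_k(u,h)\le\max\{r_k(h),q\,r_k(u)\}-\tfrac12\min\{r_k(h),q\,r_k(u)\}.
\end{equation}

\section{The local-global bridge}\label{sec:bridge}

Fix a nonsingular action $G\curvearrowright(X,\mu)$.

\begin{lemma}[Local-global bridge]\label{lem:bridge}
For Borel $K:G\times X\to[0,\infty]$ and $f:X\to[0,\infty]$,
\[
\int_X\int_GK(g,x)f(gx)\,dw_x(g)\,d\mu(x)=\int_Xf(y)\int_GK(g,g^{-1}y)\,dg\,d\mu(y).
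\]
In particular, $\int_X\int_Wf(gx)\,dw_x(g)\,d\mu(x)=|W|\int f\,d\mu$ for compact $W\subseteq G$.
\end{lemma}

\begin{proof}
For each $g$, apply \eqref{eq:RN} to $y\mapsto K(g,g^{-1}y)f(y)$, and integrate over $g$.
\end{proof}

A \textbf{sampler} assigns to each $x\in X$ a compact set $F_x\subseteq G$ of positive measure and a $\sigma$-compact set $J_x\subseteq F_x$. We require the assignment to take countably many values, each on a Borel set. Its \textbf{kernel} is $K(g,x):=\one_{J_x}(g)/w_x(F_x)$, and its \textbf{load} is $S(y):=\int_GK(g,g^{-1}y)\,dg$. By Lemma~\ref{lem:bridge}, for $f\ge0$,
\begin{equation}\label{eq:load}
\int fS\,d\mu=\int_X\frac1{w_x(F_x)}\int_{J_x}f(gx)\,dw_x(g)\,d\mu(x).
\end{equation}

\begin{lemma}[Bridge for two samplers]\label{lem:bridge2}
Let $(F_x,J_x)$ and $(F'_x,J'_x)$ be samplers with loads $S$ and $S'$. If a compact set $D$ contains all the sets $J'_x$, then
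\[
\int SS'\,d\mu\le\int_X\frac{w_x(D^{-1}J_x)}{w_x(F_x)}\,d\mu(x).
\]
\end{lemma}

\begin{proof}
Let $K,K'$ be the kernels. Apply \eqref{eq:load} with $f=S'$, then substitute $h=ug$ and use the cocycle identity:
\begin{align*}
\int SS'\,d\mu&=\int_X\int_G\int_GK(h,x)\,K'(u,u^{-1}hx)\,\rho_x(h)\,dh\,du\,d\mu(x)\\
&=\int_X\int_G\Big(\int_GK(ug,x)\,K'(u,gx)\,dw_{gx}(u)\Big)\,dw_x(g)\,d\mu(x).
\end{align*}
The inner integral vanishes unless $g\in D^{-1}J_x$. It is at most $1/w_x(F_x)$, because $\int K'(u,y)\,dw_y(u)\le1$ for all $y$.
\end{proof}

\section{Trapezoids and the tiling property}\label{sec:tiling}

\subsection{Gauges}

We recursively define continuous proper functions $\Phi_k:G/G_k\to[0,\infty)$, starting with $\Phi_0:=0$. Given $\Phi_{k-1}$, use compactness to choose a continuous increasing $\beta_k:[0,\infty)\to[2,\infty)$ with $\beta_k(t)\ge t$ such that
\[
e^{|\lambda_k(u)|},\ c_k(u,h),\ \Phi_{k-1}(u^{-1}h)\ \le\ \beta_k(t)\quad\text{whenever }\Phi_{k-1}(u),\Phi_{k-1}(h)\le t.
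\]
Put $\Theta_k(t):=\int_0^t\beta_k(s+1)^3\,ds$, so that $\Theta_k(t)\ge t$ and $\Theta_k(t)-\Theta_k(t-1)\ge\beta_k(t)^3$ for $t\ge1$. Finally, let
\[
\Phi_k:=\Theta_k\circ\Phi_{k-1}+r_k.
\]
Then $\Phi_k\ge\Phi_{k-1}$ and $\Phi_k(1)=0$. Suppose $\Phi_{k-1}(u),\Phi_{k-1}(h)\le t$, and let $b:=\beta_k(t)$. Then the number $q$ in \eqref{eq:triangle} and \eqref{eq:cone} lies in $[b^{-2},b^2]$, and by \eqref{eq:shear},
\begin{equation}\label{eq:basic}
\Phi_k(u^{-1}h)\le\Theta_k\big(\Phi_{k-1}(u^{-1}h)\big)+\delta_k(u,h)+b,\qquad\Phi_{k-1}(u^{-1}h)\le b.
\end{equation}

Say that $u$ \textbf{lowers $h$ at level $k$} if $\Phi_k(u^{-1}h)\le\Phi_k(h)-1$. The purpose of $\Theta_k$ is to make a gain at one level outweigh all losses at the next.

\begin{lemma}\label{lem:lift}
If $u$ lowers $h$ at level $k-1$ and $\Phi_{k-1}(h)\ge\Phi_k(u)+2$, then $u$ lowers $h$ at level $k$.
\end{lemma}

\begin{proof}
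Let $H:=\Phi_{k-1}(h)$ and $b:=\beta_k(H)$, so $b\ge r_k(u)+2$. By \eqref{eq:basic} and \eqref{eq:triangle},
\[
\Phi_k(u^{-1}h)\le\Theta_k(H)-b^3+r_k(h)+b^2r_k(u)+b\le\Phi_k(h)-2b^2+b\le\Phi_k(h)-1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:types}
For each $k\le d$, there are a finite Borel partition $\mathcal C_k$ of $G$ and an increasing function $T_k$ with $T_k(s)\ge s$ such that the following holds. If $u,h$ lie in the same piece of $\mathcal C_k$ and $\Phi_k(h)\ge T_k(\Phi_k(u))$, then $u$ lowers $h$ at level $k$. For $k\ge1$, the partition $\mathcal C_k$ refines $\mathcal C_{k-1}$ and determines the cone of $v_k$.
\end{lemma}

\begin{proof}
For $k=0$, take $\mathcal C_0:=\{G\}$ and $T_0(s):=s+1$; the statement is vacuous. Let $k\ge1$. Write $T$ for $T_{k-1}$, and drop the index $k$ from $\beta,\Theta,r,\delta$. Put
\[
\Xi(t):=2b^2\big(\Theta(b)+b+1\big),\quad\text{where }b=\beta(T(t)),
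\]
and call $g$ \textbf{steep} if $r(g)>\Xi(\Phi_{k-1}(g))$. Let $\mathcal C_k$ refine $\mathcal C_{k-1}$ according to the cone of $v_k(g)$ and to whether $g$ is steep. With $H_0=H_0(s):=T(s)+s+2$, define
\[
T_k(s):=\Theta(H_0)+\Xi(H_0)+s\,\beta(H_0)^2+1.
\]

Let $u,h$ be as in the statement, and put $s:=\Phi_k(u)$, $U:=\Phi_{k-1}(u)\le s$, and $H:=\Phi_{k-1}(h)$. If $H\ge H_0$, we are done by the induction hypothesis and Lemma~\ref{lem:lift}. So assume $H<H_0$. Then
\[
r(h)=\Phi_k(h)-\Theta(H)>\Xi(H_0)+s\,\beta(H_0)^2.
\]
Thus $h$ is steep, and hence so is $u$. Also $r(h)\ge q\,r(u)$, so \eqref{eq:cone} gives $\delta(u,h)\le r(h)-\frac12q\,r(u)$.

If $H\ge T(U)$, then $u$ lowers $h$ at level $k-1$, and \eqref{eq:basic} with $t=H$ yields
\[
\Phi_k(u^{-1}h)\le\Theta(H)-\beta(H)^3+r(h)+\beta(H)\le\Phi_k(h)-1.
\]
If $H<T(U)$, apply \eqref{eq:basic} with $t=T(U)$ and $b=\beta(T(U))$. Since $u$ is steep,
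\[
\Phi_k(u^{-1}h)\le\Theta(b)+r(h)-\frac{r(u)}{2b^2}+b\le r(h)-1\le\Phi_k(h)-1.\qedhere
\]
\end{proof}

\subsection{Trapezoids}

For $n\ge1$, the $n$th \textbf{trapezoid} is the compact set
\[
F_n:=\{g\in G:\Phi_k(g)\le R_{n,k}\text{ for }k=1,\dots,d\}.
\]
Here $R_{n,0}:=0$, and the numbers $R_{n,k}\ge n$ are chosen in lexicographic order, increasing in $n$, so large that:
\begin{enumerate}[(R1)]
\item\label{R1} $R_{n,k}\ge6b^2(\Theta_k(b)+b)$, where $b=\beta_k(R_{n,k-1})$;
\item\label{R2} if $n\ge2$, $u\in F_{n-1}$ and $\Phi_k(h)\le T_k(R_{n-1,k})$, then $\Phi_k(u^{-1}h)\le R_{n,k}$.
\end{enumerate}
Condition \ref{R2} can be met because $\Phi_k$ is continuous and proper on $G/G_k$.

The sequence $(F_n)$ is increasing and exhausting, and $F_1$ is a neighborhood of the identity. Each $F_n$ is regular. Indeed, \ref{R1} gives $\Theta_k(R_{n,k-1})<R_{n,k}$, so the $k$th inequality can be made strict by shrinking $v_k$. By induction on $k$, a small move of the image in $G/G_{k-1}$ then makes the earlier ones strict.

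The next proposition takes the place of the fact that one of two overlapping backward trees contains the root of the other.

\begin{prop}[Trapezoids are rooted]\label{prop:rooted}
There are $\kappa\in\mathbb N$ and partitions $F_n=F_n^1\sqcup\dots\sqcup F_n^\kappa$, $n\ge1$, with the following property. Let $h\in F_n^i$ and $u\in F_m^i$. If $m<n$, or if $m=n$ and $\chi(u)\le\chi(h)+\frac1{20}$, then $u^{-1}h\in F_n$.
\end{prop}

\begin{proof}
Label each $g\in F_n$ by its piece of $\mathcal C_d$ and by the set $\{k:r_k(g)\le R_{n,k}/3\}$. This uses $\kappa:=2^d|\mathcal C_d|$ labels. Let $u$ and $h$ have the same label, fix $k$, and put $R:=R_{n,k}$. We show that $\Phi_k(u^{-1}h)\le R$.

Suppose $m<n$. If $\Phi_k(h)\ge T_k(\Phi_k(u))$, then $u$ lowers $h$ at level $k$ by Lemma~\ref{lem:types}. Otherwise \ref{R2} applies.

Suppose $m=n$, and let $b:=\beta_k(R_{n,k-1})$. By Lemma~\ref{lem:series}, $b^{-2}\le q\le e^{1/20}<1.06$. If $r_k(u),r_k(h)\le R/3$, then \eqref{eq:cone} gives $\delta_k(u,h)\le R/2$. Otherwise both numbers lie in $(R/3,R]$, and \eqref{eq:cone} gives
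\[
\delta_k(u,h)\le R-\frac R{6b^2}\ \text{ if }r_k(h)\ge q\,r_k(u),\qquad\delta_k(u,h)\le1.06R-\frac R6\ \text{ otherwise}.
\]
As $b\ge2$, in all cases $\delta_k(u,h)\le R-R/(6b^2)$. Now \eqref{eq:basic} and \ref{R1} finish the proof.
\end{proof}

We also need that translates by suitable elements land deep inside a trapezoid. For $1\le k\le d$, $t\ge0$, a cone $Q\subseteq V_k$, and $L>0$, put
\begin{equation}\label{eq:Omega}
\Omega_L:=\{g\in G:\Phi_{k-1}(g)\le t,\ v_k(g)\in Q,\ r_k(g)\ge L\}.
\end{equation}

\begin{lemma}[Depth]\label{lem:depth}
Fix $k$, $t$ and $Q$. For every compact $E\subseteq G$ there is $L$ such that for every compact $D\subseteq\Omega_L$ there is $L'$ with
\[
ED^{-1}(\Omega_{L'}\cap F_n)\subseteq F_n\quad\text{for all }n.
\]
\end{lemma}

\begin{proof}
Let $b:=\beta_k(t)$. By \eqref{eq:basic} and \eqref{eq:triangle}, applied with $u=a^{-1}$, there is a constant $M$ such that
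\[
\Phi_{k-1}(ag)\le M\quad\text{and}\quad\Phi_k(ag)\le r_k(g)+M\qquad\text{for }a\in E\text{ and }\Phi_{k-1}(g)\le b.
\]
Take $L:=2b^2(M+b+1)$. Given $D$, choose $L'$ larger than $b^2\max_Dr_k$ and than $2+\max_{DE^{-1}}\Phi_d$. Also take it so large that $\Omega_{L'}$ misses every $F_n$ with $n<M$.

Let $a\in E$, $u\in D$, $h\in\Omega_{L'}\cap F_n$, and $g:=u^{-1}h$. Then $\Phi_{k-1}(g)\le b$. For $l<k$ we get $\Phi_l(ag)\le M\le n\le R_{n,l}$. By \eqref{eq:shear} and \eqref{eq:cone},
\[
\Phi_k(ag)\le r_k(h)-\frac L{2b^2}+b+M\le\Phi_k(h)-1.
\]
So $ua^{-1}$ lowers $h$ at level $k$. For $l>k$ we have $\Phi_{l-1}(h)\ge L'\ge\Phi_l(ua^{-1})+2$, so by Lemma~\ref{lem:lift} it lowers $h$ at all higher levels too. Hence $ag\in F_n$.
\end{proof}

\subsection{The tiling property}

\begin{lemma}[Tiling property]\label{lem:tiling}
Let $B\subseteq G$ be relatively compact and let $n:B\to\{1,2,\dots\}$ be bounded. There are finitely many roots $y_j\in B$ such that the sets $F_{n(y_j)}y_j$ cover $B$ and, for each $i\le\kappa$, the tiles $F^i_{n(y_j)}y_j$ are pairwise disjoint. In particular, each point of $G$ lies in at most $\kappa$ of the sets $F_{n(y_j)}y_j$.
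\end{lemma}

\begin{proof}
Choose the roots greedily. Among the points of $B$ not yet covered, consider those with the largest value of $n$. Take one of them at which $\chi$ is within $\frac1{20}$ of its infimum over these points. For $j<l$ we have $y_l\notin F_1y_j$. Since $F_1$ is a neighborhood of the identity and $B$ is relatively compact, the process terminates, and then $B$ is covered.

Suppose that $j<l$ and $hy_j=uy_l$, with $h\in F^i_{n(y_j)}$ and $u\in F^i_{n(y_l)}$. Either $n(y_l)<n(y_j)$, or these numbers are equal and $\chi(u)-\chi(h)=\chi(y_j)-\chi(y_l)\le\frac1{20}$. By Proposition~\ref{prop:rooted}, $y_l=u^{-1}hy_j\in F_{n(y_j)}y_j$. This contradicts the choice of $y_l$.
\end{proof}

\section{The nonsingular ergodic theorem}\label{sec:ergodic}

Fix a nonsingular action $G\curvearrowright(X,\mu)$. Write $A_n:=A_{F_n}$ and $A^*f:=\sup_nA_n|f|$.

\subsection{The maximal inequality}

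\begin{theorem}[Maximal inequality along trapezoids]\label{thm:max}
For $f\in L^1(X,\mu)$ and $\alpha>0$, we have $\mu\{A^*f>\alpha\}\le2\kappa\|f\|_1/\alpha$.
\end{theorem}

\begin{proof}
Assume $f\ge0$, fix $N$, and let $Z:=\{\max_{n\le N}A_nf>\alpha\}$. Since $G$ is amenable, there is a compact $W$ with $0<|F_NW|\le2|W|$ \cite{EG}. Fix a typical $x$, and let $B:=\{y\in W:yx\in Z\}$. By \eqref{eq:basepoint}, after we remove a null set from $B$, each $y\in B$ has an index $n(y)\le N$ with
\[
\alpha\,w_x(F_{n(y)}y)<\int_{F_{n(y)}y}f(gx)\,dw_x(g).
\]
Summing over the roots given by Lemma~\ref{lem:tiling}, we get
\[
\alpha\int_W\one_Z(gx)\,dw_x(g)\le\kappa\int_{F_NW}f(gx)\,dw_x(g).
\]
Integrating over $x$ and using Lemma~\ref{lem:bridge} gives $\alpha|W|\mu(Z)\le\kappa|F_NW|\,\|f\|_1$. Now let $N\to\infty$.
\end{proof}

\subsection{Boundaries are light}

For $s\in G$, put $\partial_sF_n:=\{h\in F_n:sh\notin F_n\}$.

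\begin{prop}\label{prop:boundary}
For each $s\in G$, we have $w_x(\partial_sF_n)/w_x(F_n)\to0$ for a.e.\ $x$.
\end{prop}

\begin{proof}
Suppose that the $\limsup$ exceeds some $\varepsilon>0$ on a Borel set $Z$ of positive measure. For $x\in Z$ and $j\ge1$, let $n_j(x)$ be the least $n\ge j$ at which the ratio exceeds $\varepsilon$. Define Borel measures on $G$ by
\[
\theta_j(D):=\int_Z\frac{w_x(D\cap\partial_sF_{n_j(x)})}{w_x(F_{n_j(x)})}\,d\mu(x).
\]
Their total masses lie in $[\varepsilon\mu(Z),1]$. As $(F_n)$ is exhausting, each compact set misses $\partial_sF_n$ for large $n$. So the distributions of $\Phi_d$ under the $\theta_j$ do not form a tight family. Let $k\ge1$ be least such that those of $\Phi_k$ do not. Then $\Phi_{k-1}$ is tight and $r_k$ is not. Since there are finitely many cones, we find $c>0$, $t\ge0$, and a cone $Q\subseteq V_k$ such that the sets \eqref{eq:Omega} satisfy
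\[
\sup_j\theta_j(\Omega_L)>c\quad\text{for every }L.
\]

We recursively choose compact sets $D_1,D_2,\dots$ and indices $j_1,j_2,\dots$. At step $i$, let $L_i$ be given by Lemma~\ref{lem:depth} for $E_i:=\{1\}\cup\bigcup_{l<i}sD_l$, and increase it so that $L_i\ge L'_l$ for all $l<i$. Choose $j_i$ and a compact $D_i\subseteq\Omega_{L_i}$ with $\theta_{j_i}(D_i)>c$. Let $L_i'$ be given by Lemma~\ref{lem:depth} for $E_i$ and $D_i$.

\begin{claim*}
For all $i$ and $n$, the sets $D_l^{-1}(D_i\cap\partial_sF_n)$, $l<i$, are pairwise disjoint subsets of $F_n$.
\end{claim*}

\begin{proof}[Proof of Claim]
For $l<i$ we have $D_i\subseteq\Omega_{L'_l}$, so $E_lD_l^{-1}(D_i\cap F_n)\subseteq F_n$. As $1\in E_l$, the sets lie in $F_n$. Suppose $u^{-1}h=u'^{-1}h'$, where $u\in D_l$, $u'\in D_{l'}$, $l'<l$, and $h,h'\in D_i\cap\partial_sF_n$. Since $su'\in E_l$, we get $sh'=su'u^{-1}h\in F_n$, contradicting $h'\in\partial_sF_n$.
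\end{proof}

Let $S_i$ be the load of the following sampler: for $x\in Z$ take $F_x:=F_{n_{j_i}(x)}$ and $J_x:=D_i\cap\partial_sF_x$, and for $x\notin Z$ take $F_x:=F_1$ and $J_x:=\emptyset$. By Lemma~\ref{lem:bridge2} and the claim,
\begin{equation}\label{eq:second}
\sum_{l<i}\int S_iS_l\,d\mu\le1\quad\text{for every }i.
\end{equation}

On the other hand, \eqref{eq:load} gives $\int S_i\,d\mu=\theta_{j_i}(D_i)>c$. Let $Y_i:=\{S_i>c/2\}$. By \eqref{eq:load}, the bound $A^*\one_{Y_i}\le1$, and Theorem~\ref{thm:max},
\[
\frac c2\le\int_{Y_i}S_i\,d\mu\le\int A^*\one_{Y_i}\,d\mu\le\frac c4+\frac{8\kappa}c\,\mu(Y_i).
\]
Thus $\mu(Y_i)\ge p:=c^2/(32\kappa)$ for all $i$. By Cauchy--Schwarz and \eqref{eq:second}, for every $m$,
\[
(mp)^2\le\int\Big(\sum_{i\le m}\one_{Y_i}\Big)^2d\mu\le m+\frac8{c^2}\sum_{l<i\le m}\int S_iS_l\,d\mu\le\Big(1+\frac8{c^2}\Big)m.
\]
This is false for large $m$.
\end{proof}

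\subsection{Pointwise convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part \ref{item:max} is Theorem~\ref{thm:max}. Proposition~\ref{prop:boundary}, applied to the action on a point, shows that $(F_n)$ is F{\o}lner.

By \ref{item:max}, the functions satisfying \ref{item:ptwise} form a closed subspace of $L^1(X,\mu)$. It contains the invariant functions. For $s\in G$, put $\hat s\varphi(x):=\varphi(sx)\rho_x(s)$, and suppose that $\varphi$ and $\hat s\varphi$ are both bounded. By \eqref{eq:RN}, $\varphi-\hat s\varphi$ has conditional expectation $0$. The cocycle identity and the left invariance of $dg$ give, for a.e.\ $x$,
\[
\int_{F_n\cap s^{-1}F_n}\hat s\varphi(gx)\,dw_x(g)=\int_{sF_n\cap F_n}\varphi(gx)\,dw_x(g).
\]
Hence
\[
|A_n(\varphi-\hat s\varphi)(x)|\le\|\varphi\|_\infty\frac{w_x(\partial_{s^{-1}}F_n)}{w_x(F_n)}+\|\hat s\varphi\|_\infty\frac{w_x(\partial_sF_n)}{w_x(F_n)},
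\]
which tends to $0$ a.e.\ by Proposition~\ref{prop:boundary}. So the subspace also contains $\varphi-\hat s\varphi$.

Let $\psi\in L^\infty(X,\mu)$ annihilate this subspace. For each $s$, the functions $\varphi$ as above are dense in $L^1$, and $\int\psi\varphi\,d\mu=\int\psi\,\hat s\varphi\,d\mu=\int\psi(s^{-1}y)\varphi(y)\,d\mu(y)$. Thus $\psi$ is invariant. It then annihilates itself, so $\psi=0$. By Hahn--Banach, the subspace is all of $L^1(X,\mu)$.
\end{proof}

\section{Groups with a saddle}\label{sec:saddle}

A \textbf{star of size $m$} in $F\subseteq G$ is a list $h_1,\dots,h_m\in F$ such that $h_j^{-1}h_i\notin F$ whenever $i\ne j$. Equivalently, the translates $Fh_i^{-1}$ all contain the identity, but none contains the root of another. It is well known that such configurations violate the maximal inequality (cf.\ \cite{Hoc10}).

\begin{lemma}\label{lem:star}
Let $F\ni1$ be a regular compact set with a star of size $m$. For the translation action on $G$, there are a probability measure $\mu$ equivalent to Haar measure and $f\ge0$ with $\|f\|_1=1$ and $\mu\{A_Ff>m/2\}\ge\frac12$.
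\end{lemma}

\begin{proof}
As $F$ is regular, we may perturb the star so that all $h_i$ are interior points. Then there are open sets $U\ni1$ and $U_i\ni h_i^{-1}$ such that for $y\in U_i$, the set $Fy$ contains $U$ and misses $U_j$ for $j\ne i$. In particular, the $U_i$ are disjoint. Choose $\mu$ with $\mu(U_i)\ge(1-\frac1{2m})/m$ for all $i$, and let $f:=\one_U/\mu(U)$. For this action, $A_Ff(y)=\mu(Fy)^{-1}\int_{Fy}f\,d\mu$. For $y\in\bigcup_iU_i$ we have $\mu(Fy)<\frac3{2m}$, so $A_Ff(y)=1/\mu(Fy)>m/2$.
\end{proof}

Taking $m>4C$, we see that Theorem~\ref{thm:converse} follows from the next proposition.

\begin{prop}\label{prop:stars}
Let $G$ be a connected amenable Lie group with a saddle $a$, and let $m\ge2$. There is a compact set $K\subseteq G$ such that every compact $F\supseteq K$ has a star of size $m$.
\end{prop}

The rest of the section proves this.

\subsection{An expanding and a contracting quotient}

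Let $N$ be the nilradical of $G$, which is closed. Since $G$ is amenable, its Levi subalgebras are compact \cite[Chapter 3]{Pat}. So the Lie algebra of $G/N$ is the sum of an abelian and a compact one, and the eigenvalues of $a$ on it have modulus $1$. The maximal compact subgroup $N_0$ of $N$ is a torus, normal and hence central in $G$, and $N/N_0$ is simply connected. Let $V$ be the abelianization of $N/N_0$. The eigenvalues of $a$ on the Lie algebra of $N/N_0$ are products of its eigenvalues on $V$. Hence $a$ has eigenvalues on $V$ both outside and inside the unit circle.

Let $V_+$ and $V_-$ be the corresponding sums of generalized eigenspaces. Projecting onto them gives surjective continuous homomorphisms $\pi_\pm:N\to V_\pm$. These intertwine conjugation by $a$ with linear maps $a_\pm$, where $|\det a_\pm|=e^{\pm\gamma_\pm}$ and $\gamma_\pm>0$. The element $na^t$ acts on $V$ as $a^t$ does. So the cosets $Na^t$, $t\in\Z$, are distinct, and a compact set meets only finitely many of them. Put $\pi_\pm(na^t):=\pi_\pm(n)$. For $u\in Na^t$ and $h\in Na^{t'}$, we have $u^{-1}h\in Na^{t'-t}$ and
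\begin{equation}\label{eq:pi}
\pi_\pm(u^{-1}h)=a_\pm^{-t}\big(\pi_\pm(h)-\pi_\pm(u)\big).
\end{equation}

\subsection{Profiles}

Let $F$ be a compact set with no star of size $m$. Call $(t,x,y)\in\Z\times\R^2$ a \textbf{profile} if some random element $h$ of $F\cap Na^t$ is such that $\pi_+(h)$ and $\pi_-(h)$ have Lebesgue densities bounded by $e^{-\gamma_+x}$ and $e^{-\gamma_-y}$, respectively. We call $t$ its \textbf{level} and $x+y$ its \textbf{size}. Decreasing $x$ or $y$ in a profile gives a profile. Let $c:=2\log m/\min\{\gamma_+,\gamma_-\}$.

\begin{lemma}\label{lem:closure}
Any list of $m$ profiles has two entries $(t,x,y)$ and $(t',x',y')$, in different positions, such that
\[
\big(t'-t,\ \max\{x,x'\}-t-c,\ \max\{y,y'\}+t-c\big)
\]
is a profile.
\end{lemma}

\begin{proof}
Take independent witnesses $h_1,\dots,h_m$. They never form a star, so for some $i\ne j$ the event $h_j^{-1}h_i\in F$ has probability at least $m^{-2}$. Let $(t,x,y)$ and $(t',x',y')$ be the $j$th and $i$th profiles. The density of a difference of independent variables obeys the smaller of their two bounds. So by \eqref{eq:pi}, the densities of $\pi_+(h_j^{-1}h_i)$ and $\pi_-(h_j^{-1}h_i)$ are at most $e^{-\gamma_+(\max\{x,x'\}-t)}$ and $e^{-\gamma_-(\max\{y,y'\}+t)}$. Conditioning on the event multiplies these bounds by at most $m^2$.
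\end{proof}

Since $F$ is compact, only finitely many levels occur, and the supremum $M(t)$ of the sizes of profiles of level $t$ is finite. For $P\in\R$, let $\Lambda(P)$ be the set of levels $t$ with $M(t)>P$.

\begin{lemma}\label{lem:jump}
There is an increasing function $\xi:\mathbb N\to\mathbb N$, depending only on $m$ and $c$, such that $|\Lambda(P-2c-1)|\le\xi(|\Lambda(P)|)$ for all $P$.
\end{lemma}

\begin{proof}
Put $p:=P-2c-1$, $D:=6c+2$, and $\ell:=16m^6|\Lambda(P)|+m^2$. We show that $|\Lambda(p)|\le\ell^2(4D+1)$. Suppose not. For each $t\in\Lambda(p)$, choose a profile $(t,x_t,p-x_t)$.

There are $\ell$ levels in $\Lambda(p)$ for which either the numbers $x_t$ are pairwise at least $D$ apart, or the numbers $x_t-t$ are. Indeed, otherwise each of these two sets of numbers is covered by $\ell$ intervals of length $2D$, which leaves at most $\ell^2(4D+1)$ values for their difference $t$. From these $\ell$ levels, greedily choose $m^2$ so that $\pm t_1\pm t_2\pm t_3\pm t_4\notin\Lambda(P)$ for any four distinct chosen levels. This is possible because each step has at most $16m^6|\Lambda(P)|$ forbidden values.

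Split the chosen profiles into $m$ lists of length $m$. Apply Lemma~\ref{lem:closure} to each list, and then once more to the $m$ resulting profiles. We obtain four distinct chosen levels $t_1,\dots,t_4$ and a profile of level $(t_4-t_3)-(t_2-t_1)$. Writing $x_i$ for $x_{t_i}$, its size is $p-4c+\max\Sigma-\min\Sigma$, where
\[
\Sigma:=\{x_1-t_1,\ x_2-t_1,\ x_3-t_3,\ x_4-t_3\}.
\]
The diameter of $\Sigma$ is at least $|x_1-x_2|$ and at least $|(x_1-t_1)-(x_3-t_3)|$, so it is at least $D$. The size is therefore at least $p-4c+D>P$. So the level lies in $\Lambda(P)$, contrary to our choice.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stars}]
We show that if $F$ has no star of size $m$, then the number of levels is bounded in terms of $m$ and $c$. This suffices. Indeed, if $U$ is a compact neighborhood of the identity in $N$, then normalized Haar measure on $U$ shows that $t$ is a level whenever $Ua^t\subseteq F$. So we can take for $K$ a union of sufficiently many sets $Ua^t$.

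Choose levels $t_1,t_2,\dots$ recursively, and put $\Lambda_i:=\Lambda(M(t_i)-2c-1)$. Let $t_j$ maximize $M$ among the levels $t$ such that $\pm(t-t_i)\notin\Lambda_i$ for all $i<j$. At most $2\sum_{i<j}|\Lambda_i|$ levels are excluded, and every level in $\Lambda(M(t_j))$ is among them. By Lemma~\ref{lem:jump},
\[
|\Lambda_j|\le\xi\Big(2\sum_{i<j}|\Lambda_i|\Big).
\]
So if the number of levels exceeds a bound depending only on $m$ and $c$, the process runs for $m$ steps.

In that case, choose for each $j\le m$ a profile of level $t_j$ and size greater than $M(t_j)-1$. Lemma~\ref{lem:closure} gives $i<j$ and a profile of level $\pm(t_j-t_i)$ whose size exceeds $M(t_i)-1-2c$. This level lies in $\Lambda_i$, contradicting the choice of $t_j$.
\end{proof}

\section{Applications and examples}\label{sec:apps}

\subsection{Actions preserving an infinite measure}

\begin{proof}[Proof of Corollary~\ref{cor:ratio}]
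Choose $h_0>0$ with $\int h_0\,dm=1$, and let $d\mu:=h_0\,dm$. Then $\rho_x(g)=h_0(gx)/h_0(x)$, so the quotient in question is $A_{F_n}(f/h_0)/A_{F_n}(h/h_0)$. By Theorem~\ref{thm:main} and ergodicity, the numerator and denominator converge a.e.\ to $\int f\,dm$ and $\int h\,dm$.
\end{proof}

\subsection{Polynomial growth and negative curvature}

A connected Lie group has polynomial growth if and only if all eigenvalues of all $\Ad(g)$ have modulus $1$ \cite{Gui,Jen}. Such a group has no saddle.

By Heintze's theorem \cite{Hei}, a simply connected solvable Lie group of dimension at least $2$ with a left-invariant metric of negative curvature has the form $N\rtimes\R$. Here $N$ is nilpotent, and $\R$ acts through a derivation whose eigenvalues $z_1,\dots,z_l$ have positive real parts. The eigenvalues of $\Ad(n,t)$ are $1$ and the numbers $e^{tz_i}$, so again there is no saddle. Theorem~\ref{thm:main} thus applies to both classes.

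\subsection{Iwasawa groups}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
The group $N$ is nilpotent, so it has no saddle. For $H$ in the Lie algebra of $A$ and $n\in N$, the eigenvalues of $\Ad(\exp(H)n)$ on the Lie algebra of $AN$ are $1$ and the numbers $e^{\alpha(H)}$, where $\alpha$ ranges over the positive restricted roots. If $\dim A=1$, these roots are positive multiples of one another, so there is no saddle. If $\dim A\ge2$, then two simple roots are linearly independent, and they take opposite signs at some $H$. Then $\exp H$ is a saddle. Now apply Corollary~\ref{cor:class}.
\end{proof}

The measures in Theorem~\ref{thm:converse} vary with $n$, so that theorem does not produce a single action along which the averages diverge. This leaves the following open.

\begin{question}\label{q}
Can a connected Lie group with a saddle have a F{\o}lner sequence satisfying Theorem~\ref{thm:main}\ref{item:ptwise} for all nonsingular actions?
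\end{question}

\begin{thebibliography}{LLLO23}

\bibitem[Bec83]{Bec} M.~E. Becker, \emph{A ratio ergodic theorem for groups of measure-preserving transformations}, Illinois J. Math. \textbf{27} (1983), 562--570.

\bibitem[BN14]{BN} L.~Bowen and A.~Nevo, \emph{A horospherical ratio ergodic theorem for actions of free groups}, Groups Geom. Dyn. \textbf{8} (2014), 331--353.

\bibitem[Cal68]{Cal} A.~P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{59} (1968), 349--353.

\bibitem[Che19]{Chen} Q.~Chen, \emph{A Hopf's ratio ergodic theorem for Heisenberg group}, honors thesis, University of California, San Diego, 2019.

\bibitem[EG67]{EG} W.~R. Emerson and F.~P. Greenleaf, \emph{Covering properties and F{\o}lner conditions for locally compact groups}, Math. Z. \textbf{102} (1967), 370--384.

\bibitem[Fel07]{Fel} J.~Feldman, \emph{A ratio ergodic theorem for commuting, conservative, invertible transformations with quasi-invariant measure summed over symmetric hypercubes}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 1135--1142.

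\bibitem[GS90]{GS} S.~Giulini and P.~Sj\"ogren, \emph{A note on maximal functions on a solvable Lie group}, Arch. Math. (Basel) \textbf{55} (1990), 156--160.

\bibitem[Gui73]{Gui} Y.~Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France \textbf{101} (1973), 333--379.

\bibitem[HS03]{HS} W.~Hebisch and T.~Steger, \emph{Multipliers and singular integrals on exponential growth groups}, Math. Z. \textbf{245} (2003), 37--61.

\bibitem[Hei74]{Hei} E.~Heintze, \emph{On homogeneous manifolds of negative curvature}, Math. Ann. \textbf{211} (1974), 23--34.

\bibitem[Hoc10]{Hoc10} M.~Hochman, \emph{A ratio ergodic theorem for multiparameter non-singular actions}, J. Eur. Math. Soc. \textbf{12} (2010), 365--383.

\bibitem[Hoc13]{Hoc13} M.~Hochman, \emph{On the ratio ergodic theorem for group actions}, J. Lond. Math. Soc. (2) \textbf{88} (2013), 465--482.

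\bibitem[Hop37]{Hopf} E.~Hopf, \emph{Ergodentheorie}, Springer, Berlin, 1937.

\bibitem[Hur44]{Hur} W.~Hurewicz, \emph{Ergodic theorem without invariant measure}, Ann. of Math. (2) \textbf{45} (1944), 192--206.

\bibitem[Jar17]{Jar} K.~Jarrett, \emph{An ergodic theorem for non-singular actions of the Heisenberg groups}, arXiv:1702.04157.

\bibitem[Jen73]{Jen} J.~W. Jenkins, \emph{Growth of connected locally compact groups}, J. Funct. Anal. \textbf{12} (1973), 113--127.

\bibitem[LLLO21]{LLLO} O.~Landesberg, M.~Lee, E.~Lindenstrauss, and H.~Oh, \emph{Horospherical invariant measures and a rank dichotomy for Anosov groups}, arXiv:2106.02635.

\bibitem[LDR19]{LR} E.~Le Donne and S.~Rigot, \emph{Besicovitch covering property on graded groups and applications to measure differentiation}, J. Reine Angew. Math. \textbf{750} (2019), 241--297.

\bibitem[Lin01]{Lin01} E.~Lindenstrauss, \emph{Pointwise theorems for amenable groups}, Invent. Math. \textbf{146} (2001), 259--295.

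\bibitem[Lin06]{Lin06} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, with an appendix joint with D.~Rudolph, Ann. of Math. (2) \textbf{163} (2006), 165--219.

\bibitem[Pat88]{Pat} A.~L.~T. Paterson, \emph{Amenability}, Math. Surveys Monogr., vol.~29, Amer. Math. Soc., Providence, RI, 1988.

\bibitem[TZ20]{TZ} A.~Tserunyan and J.~Zomback, \emph{A backward ergodic theorem along trees and its consequences for free group actions}, arXiv:2012.10522.

\bibitem[Wan26]{Wang} E.~Wang, \emph{A backward ergodic theorem for uncountable-to-one transformations}, arXiv:2605.29323.

\end{thebibliography}

\end{document}
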